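\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal O}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sH}{\mathcal H}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sP}{\mathcal P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\step}[2]{\smallskip\noindent\fbox{\scshape Step #1.} \emph{#2}}

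\begin{document}
\title[Theta divisors and Witt vectors]{Generic vanishing, Witt vectors and the singularities of theta divisors in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hacon and Patakfalvi deduced from generic vanishing that irreducible theta divisors, and the associated pluri-theta pairs, are $F$-regular on abelian varieties without supersingular factors. We treat all abelian varieties. Up to translation there is at most one pluri-theta pair of index prime to $p$ and with zero integral part that is not strongly $F$-regular, and we identify it. With no exception, these pairs are quasi-$F$-regular and irreducible theta divisors are $2$-quasi-$F$-regular. The number $2$ is optimal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Generic vanishing is the main tool for bounding the singularities of theta divisors. In positive characteristic its structural part breaks down on supersingular abelian varieties. This article determines how it breaks down for the sheaves attached to theta divisors, and uses Witt vectors to treat the cases that are left over.

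\subsection{Background}

\subsubsection{Characteristic zero}
Let $(A,\Theta)$ be a complex principally polarized abelian variety (PPAV) with $\Theta$ irreducible. Ein and Lazarsfeld \cite{EL97} showed that $\Theta$ is normal with rational singularities. Their proof rests on the theorem of Green and Lazarsfeld \cite{GL91} that cohomology support loci are unions of translates of abelian subvarieties.

\subsubsection{Positive characteristic}
Generic vanishing for Cartier modules was developed in \cite{HP16,HP20} and refined by Baudin \cite{Bau25}. The analogue of the Green--Lazarsfeld theorem is the torsion property \cite[Theorem 1.1(4)]{HP20}. It depends on \cite{PR04} and assumes that $A$ has no supersingular factor. Under this assumption, and for $\Theta$ irreducible, Hacon and Patakfalvi prove:
\begin{itemize}
\item[(T)] $\Theta$ is strongly $F$-regular (\cite[Theorem 1.7]{HP20}, credited there to Watson \cite{Wat16});
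\item[(P)] $(A,D/m)$ is strongly $F$-regular if $D\in|m\Theta|$, $p\nmid m$ and $\lfloor D/m\rfloor=0$ \cite[Theorem 1.11]{HP20}.
\end{itemize}
For arbitrary $A$, Hacon \cite{Hac11} had shown that $(A,D/m)$ is a limit of strongly $F$-regular pairs.

\subsection{A generic vanishing type result}
\emph{Throughout, $k$ is algebraically closed of characteristic $p>0$, and $(A,\Theta)$ is a PPAV over $k$ of dimension $g\geq2$ with $\Theta$ irreducible.} By a \emph{centre} of a pair $(A,\Delta)$ we mean a centre of $F$-purity \cite{Sch10} other than $A$.

\begin{theorem}\label{thm:centres}
Consider effective $\bZ_{(p)}$-divisors $\Delta$ numerically equivalent to $\Theta$.
\begin{enumerate}
\item {\scshape structure:} Every centre of $(A,\Delta)$ is a closed point or a translate of $\Theta$. At most one centre is a point.
\item {\scshape existence:} Some $\Delta$ has the origin as a centre if and only if $A$ is supersingular and defined over $\overline\bF_p$.
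\item {\scshape uniqueness:} In that case this divisor is unique. We call it $\Delta_A$.
\end{enumerate}
\end{theorem}

Thus, for a non-zero Cartier structure on $\sO_A(\Theta)$, the locus $V^0$ of a non-zero proper Cartier submodule is either a torsion point or a translate of $\Theta$. The second possibility comes only from $\Delta_A$. For these modules, Theorem \ref{thm:centres} replaces the torsion property on every $A$.

\subsection{Geometry of theta and pluri-theta divisors}
Tanaka, Witaszek and Yobuko \cite{TWY} defined $n$-quasi-$F$-regularity using Witt vectors of length $n$; see Section \ref{ss:qFr}. The case $n=1$ is strong $F$-regularity, and \emph{quasi-$F$-regular} means $n$-quasi-$F$-regular for some $n$. In our setting it implies klt \cite{KTTWYY}. We use these terms locally, at all closed points.

\begin{theorem}\label{thm:pairs}
Let $\Delta\equiv\Theta$ be an effective $\bZ_{(p)}$-divisor with $\lfloor\Delta\rfloor=0$. Then $(A,\Delta)$ is quasi-$F$-regular. It fails to be strongly $F$-regular if and only if $A$ is supersingular and defined over $\overline\bF_p$, and $\Delta$ is a translate of $\Delta_A$.
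\end{theorem}

Recall that $A$ is \emph{superspecial} if, ignoring the polarization, it is isomorphic to a product of supersingular elliptic curves.

\begin{theorem}\label{thm:theta}
The divisor $\Theta$ is normal and $2$-quasi-$F$-regular. Moreover:
\begin{enumerate}
\item $\Theta$ fails to be strongly $F$-regular if and only if $A$ is superspecial and $\Delta_A$ is a translate of $\Theta$.
\item For $p=2$ this happens for every superspecial $A$.
\item For $p=3$ it happens if the PPAV has an automorphism $\omega$ such that $\omega^2+\omega+1=0$ and $\ker(1+2\omega)$ is the kernel of Frobenius.
\item For each $g$, it happens for only finitely many $p$, and for finitely many PPAVs in each such characteristic.
\end{enumerate}
\end{theorem}

Cases (2) and (3) occur (Example \ref{ex:E8}), so length $2$ cannot be lowered to $1$. The two theorems also give the exact range of validity of the results of \cite{HP20}: \emph{if $A$ is supersingular and defined over $\overline\bF_p$, then exactly one of \textup{(T)} and \textup{(P)} fails, and for every other $A$ both hold.}

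What we do not decide in general is which of the two fails for a superspecial $A$ in odd characteristic. In particular, the following is left open.

\begin{question}
Is $\Theta$ always strongly $F$-regular for $p\geq5$? Is the condition in Theorem \ref{thm:theta}(3) necessary for $p=3$?
\end{question}

\begin{remark}
We use the $V$-modules of \cite{HP20} and the theta-duals of Pareschi and Popa \cite{PP08}. For $\Delta=\Theta$, the section $s$ of Section \ref{ss:cartier} is an analogue of Raynaud's theta divisor \cite{Ray82}, and the condition defining $\Delta_A$ parallels the Dirac property studied in \cite{Ton07}. The first order argument of Section \ref{sec:theta} is modelled on the deformation method of Green and Lazarsfeld, with the operator $Fd$ on $W_2\sO$ in place of Hodge symmetry.
\end{remark}

\subsection{Structure of the article}
\begin{itemize}
\item Section \ref{sec:prelim} fixes notation and proves a lemma on sums of subvarieties.
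\item Section \ref{sec:loci} determines the positive dimensional centres.
\item Section \ref{sec:points} completes the proof of Theorem \ref{thm:centres} and gives the examples.
\item Sections \ref{sec:theta} and \ref{sec:pairs} prove Theorems \ref{thm:theta} and \ref{thm:pairs}.
\end{itemize}

\section{Preliminaries and notation}\label{sec:prelim}

\begin{itemize}
\item $L=\sO_A(\Theta)$, and $\theta$ spans $H^0(A,L)$. The scheme-theoretic stabilizer of $\Theta$ is trivial.
\item We identify $A$ with its dual by the polarization, so that $\sP=m^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}$ is the Poincar\'e bundle. Put $P_a=\sP|_{A\times a}$. The section $\theta_a(x)=\theta(x+a)$ spans $H^0(A,L\otimes P_a)$.
\item $\Phi=Rp_{2*}(p_1^*(-)\otimes\sP)$ is Mukai's equivalence \cite{Muk81}. We have $\Phi(L)=L^{-1}$ and $\Phi(k(x))=P_x$.
\item For $q=p^e$, the absolute $q$-Frobenius is $F_q$. We identify $A^{(q)}$ with $A$ as a scheme, and write $V_q$ for the Verschiebung $A^{(q)}\to A$. It is finite flat of degree $q^g$ and agrees with $[q]$ on points. Also $V_q^*L\equiv L^q$ and $\Phi\circ F_{q*}=V_q^*\circ\Phi$. In products over $k$, we read $F_q$ as the relative Frobenius $A\to A^{(q)}$.
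\item $F$ and $V$ without subscripts are the operators on Witt vectors.
\item For a closed subset $Z\subseteq A$, its \emph{theta-dual} is
$Z^*=\{a\mid Z+a\subseteq\Theta\}=V^0(\sI_Z\otimes L)$,
with the reduced structure.
\end{itemize}

\subsection{Cartier structures on $L$}\label{ss:cartier}
Let $\Delta\equiv\Theta$ be an effective $\bZ_{(p)}$-divisor, and choose $q$ with $(q-1)\Delta$ integral. After replacing $\Theta$ by a translate, $(q-1)\Delta=\dv(t)$ with $t\in H^0(A,L^{q-1})$. The trace of Frobenius gives
\[
C\colon F_{q*}L\to L,\qquad C(u)=\Tr(tu).
\]
Every non-zero map $F_{q*}L\to L$ arises in this way. Iterating $C$ replaces $q$ by a power and does not change $\Delta$.

A closed subscheme $Z$ is \emph{compatible} if $C$ preserves $\sI_Z\otimes L$. The centres of $(A,\Delta)$ are the proper subvarieties compatible with some iterate of $C$. The pair is strongly $F$-regular exactly when it has no centre \cite{Sch10}.

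The morphism $\Phi(C)\colon V_q^*L^{-1}\to L^{-1}$ is a non-zero section $s\in H^0(A,V_q^*L\otimes L^{-1})$. It is characterized by
\begin{equation}\label{eq:s}
C(\theta_{V_qb})=s(b)\,\theta_b
\end{equation}
for all scheme-valued points $b$. As $\Phi$ is an equivalence, $t\mapsto s$ is a bijection between the two spaces of sections.

By \eqref{eq:s}, $C$ is surjective at $x$ as soon as $s(b)\theta(x+b)\neq0$ for some $b$. So $C$ is surjective everywhere (compare \cite{Hac11}). Locally we can write $1=C(h)$, and then $f=C(hf^q)$ for all $f$. Hence a compatible subscheme $Z$ is reduced, and $C$ is surjective on $\sI_Z\otimes L$. The components of $Z$ are compatible, since their ideals are locally of the form $(\sI_Z:f)$.

\subsection{Quasi-$F$-regularity}\label{ss:qFr}
Let $(R,\fm)$ be the local ring at a closed point of a normal Gorenstein variety of dimension $d$. For a $\bQ$-divisor $D$, let $W_nR(D)$ be the module of Witt vectors $(f_0,\dots,f_{n-1})$ with $\dv(f_i)+p^iD\geq0$. Fix an effective principal divisor $E$ and put
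\[
H_n(D)=H^d_\fm(W_nR(D)),\qquad
M_n(D)=\bigcap_{\epsilon>0}\ \bigcup_{j\geq 1}\ \ker\Big(H_n(D)\xrightarrow{F^j}H_n\big(p^j(D+\epsilon E)\big)\Big).
\]
As $H_n(D)$ is Artinian, the intersection is attained for small $\epsilon$. By the definition and the local cohomology criterion \cite[Lemma 3.10]{TWY}, a pair $(R,\Delta)$ with $\lfloor\Delta\rfloor=0$ is \emph{$n$-quasi-$F$-regular} if and only if the restriction $M_n(\Delta)\to H^d_\fm(R)$ is zero for every $E$.

The module $M_1(\Delta)$ is killed by the test ideal $\tau(R,\Delta)$. Frobenius maps $M_n(D)$ to $M_n(pD)$, and restriction maps it to $M_1(D)$. We only need the cases where $R$ is regular or $D=0$. There $V$ is injective on the relevant local cohomology groups, because $R$ is Cohen--Macaulay. So the $i$-th graded piece of $M_n(D)$ for the $V$-filtration of $H_n(D)$ lies in $M_1(p^iD)$.

\subsection{Sums of subvarieties}
Statements of the following type were proved in all characteristics by Debarre and Moonen \cite{DM25}, where the earlier complex results are also discussed. We include a short proof of the version we need.

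\begin{lemma}\label{lem:sum}
Let $Y$ and $Z$ be irreducible closed subvarieties of an abelian variety. If $X=Y+Z$ has finite stabilizer, then $\dim X=\dim Y+\dim Z$.
\end{lemma}

\begin{proof}
Suppose not. The fibres $Z\cap(x-Y)$ of $Y\times Z\to X$ then meet every hyperplane section of $Z$. Repeatedly replacing $Z$ by a suitable component of such a section, we may assume $\dim Y+\dim Z=\dim X+1$. Let $\Gamma$ be the projection to $Z$ of a general fibre, viewed as an effective $1$-cycle.

The $\ell$-adic homology of the abelian variety, with the Pontryagin product $*$, is the exterior algebra on a basis $(e_i)$ of $H_1$. Let $\alpha_{ij}\in H^2$ be dual to $e_i*e_j$. Cap product is contraction, so
\[
\sum_{i<j}e_i*e_j*(\alpha_{ij}\cap w)=\binom n2w\qquad\text{for }w\in H_n.
\]
For $\alpha\in H^2$, the class $[Y]*(\alpha\cap[Z])$ comes from the top homology of $X$. Computing over a general point of $X$ shows that it equals $(\alpha\cdot\Gamma)[X]$. Therefore
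\[
[\Gamma]*[X]=\binom{2\dim Z}{2}\,[Y]*[Z]=0 .
\]
Since $\Gamma$ is effective, $\dim(X+\Gamma_1)=\dim X$ for a component $\Gamma_1$ of $\Gamma$. Then $\Gamma_1-\Gamma_1$ stabilizes $X$, a contradiction.
\end{proof}

\section{Cohomology support loci of compatible ideals}\label{sec:loci}

We keep the notation of Section \ref{ss:cartier}.

\begin{lemma}\label{lem:fibre}
Let $a\in A(k)$, let $S=V_q^{-1}(a)$ be the scheme-theoretic fibre, and let $Z\subseteq A$ be a closed subscheme. The composite
\[
F_{q*}P_{-a}\xrightarrow{\ \theta_a\ }F_{q*}L\xrightarrow{\ C\ }L
\]
has image in $\sI_Z\otimes L$ if and only if $s(b)\theta(x+b)$ vanishes on $Z\times S$. In particular $s|_S\neq0$.
\end{lemma}

\begin{proof}
The pullback of $\sP|_{A\times S}$ by $F_q\times1$ is $P_a\boxtimes\sO_S$. So a local generator of $\sP^{-1}|_{A\times S}$ pulls back to $\sum u_i\otimes\beta_i$, where $(\beta_i)$ is a basis of $\sO_S$ and the $u_i$ are local sections of $P_{-a}$. On a fibre of $F_q$ this element is, up to translation and a unit of $\sO_S$, the Cartier pairing between $\ker F_q$ and $\ker V_q$. That pairing is perfect, so $(u_i)$ is a local basis of $F_{q*}P_{-a}$. By \eqref{eq:s},
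\[
\sum C(u_i\theta_a)\otimes\beta_i=s(b)\theta(x+b),
\]
which proves the equivalence. For the last assertion take $Z=A$, noting that the composite is not zero.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $\emptyset\neq Z\subsetneq A$ be compatible. Then $Z^*\neq\emptyset$, and $[q]$ permutes the components of $Z^*$. Let $Y$ be a component, of codimension $c$, and replace $C$ by an iterate so that $[q]Y=Y$. Then:
\begin{enumerate}
\item $Y^*$ is compatible;
\item $H^{c-1}(Z,L\otimes P_y)\neq0$ for every $y\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{The transform of $\Omega=\sI_Z\otimes L$.}
Let $\Lambda_n=V_q^{n*}\Lambda_0$ be the derived dual of $\Phi(F_{q*}^n\Omega)$. By \cite[Theorem 3.1.1]{HP16}, the homotopy colimit $\Lambda$ of the $\Lambda_n$ is a sheaf, from which $\varprojlim F^n_{q*}\Omega$ is recovered by Fourier--Mukai transform and duality. This inverse limit is non-zero, because $C$ is surjective on $\Omega$. Hence $\Lambda\neq0$.

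For a coherent sheaf $\sG$, the complex $\Phi(\sG)$ is locally represented by free modules in degrees $\geq0$. It follows that $L=\Phi(L)^\vee\to\sH^0(\Lambda_0)$ is surjective. Write $\sH^0(\Lambda_0)=L/\sJ L$. By base change, the zero set of $\sJ$ is $Z^*$, which is therefore non-empty. Functoriality gives
\begin{equation}\label{eq:J}
s\sJ\subseteq V_q^*\sJ .
\end{equation}

If $a\in Z^*$, then $s\sJ$ vanishes on $V_q^{-1}(a)$, while $s$ does not. So this fibre meets $Z^*$. Thus $Z^*\subseteq[q]Z^*$. As $[q]$ is finite, descending induction on the dimension shows that $[q]$ permutes the components.

\step{2}{We have $s\sI_Y\subseteq V_q^*\sI_Y$.}
By flatness, $V_q^{-1}Y$ has no embedded points. By Step 1, its components other than $Y$ are not contained in $Z^*$. So \eqref{eq:J} gives $s\in V_q^*\sI_Y$ at their generic points. Let $(O,\fm)$ be the local ring of $A$ at the generic point $\xi$ of $Y$. Lemma \ref{lem:fibre} now forces $s\notin V_q^*\fm$.

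For an $\fm$-primary ideal $\fa$ put $T(\fa)=(V_q^*\fa:s)$. The ring $O/V_q^*\fa$ is finite free over $O/\fa$, and $s$ is part of a basis. Hence $V_q^*f\in T(\fa)$ if and only if $f\in\fa$. In particular $T$ is injective. It also preserves inclusions, $T(\fm)\subseteq\fm$, and $\sJ_\xi\subseteq T(\sJ_\xi)$. So the ideals $T^n(\fm)$ decrease and contain the $\fm$-primary ideal $\sJ_\xi$. They stabilize, and injectivity gives $T(\fm)=\fm$.

This proves Step 2. It also shows that $s\colon L|_Y\to V_q^*(L|_Y)$ is injective at $\xi$.

\step{3}{Proof of (1).}
Let $Z_1$ be the subscheme cut out by the $\theta_y$ with $y\in Y(k)$. As $Y$ is reduced, $\theta(x+b)$ vanishes on $Z_1\times Y$. By Step 2, $s(b)\theta(x+b)$ vanishes on $Z_1\times V_q^{-1}Y$. Lemma \ref{lem:fibre}, applied to all $a\in Y(k)$, shows that $Z_1$ is compatible. It is therefore reduced and equal to $Y^*$.

\step{4}{Proof of (2).}
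The module $\Lambda_\xi$ surjects onto $\varinjlim V_q^{n*}(L|_Y)_\xi$, whose transition maps are injective. So $\Lambda_\xi\neq0$. It is a direct limit of $O$-modules of finite length, so its socle $\operatorname{Tor}^O_c(\Lambda_\xi,k(\xi))$ is non-zero. Hence $\sH^{-c}(\Lambda_n\otimes^Lk(\xi))\neq0$ for some $n$. Since $V_q(\xi)=\xi$, the same holds for $n=0$.

By base change and semicontinuity, $H^c(A,\Omega\otimes P_y)\neq0$ for all $y\in Y$. As $c\geq1$, this group is a quotient of $H^{c-1}(Z,L\otimes P_y)$.
\end{proof}

\begin{proposition}\label{prop:positive}
Every centre of positive dimension is a translate of $\Theta$.
\end{proposition}

\begin{proof}
Let $Z$ be such a centre. If $Z^*$ is finite, Lemma \ref{lem:dual} with $c=g$ gives $\dim Z=g-1$. Then $Z=\Theta-y$ for $y\in Z^*$.

It remains to exclude pairs $(Z,Y)$ in which $Z$ is a centre, $Y$ is a component of $Z^*$, and both have positive dimension. Choose such a pair with $\dim Y=g-c$ maximal. We have $c\geq2$, since otherwise $Z-Z$ would stabilize $\Theta$. After passing to an iterate of $C$, the set $Z_1=Y^*$ is compatible. Since $Y\subseteq Z_1^*\subseteq Z^*$, the variety $Y$ is a component of $Z_1^*$. Thus
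\begin{equation}\label{eq:top}
H^{c-1}(Z_1,L\otimes P_y)\neq0\qquad\text{for all }y\in Y.
\end{equation}

\step{1}{We have $\dim Z_1=c-1$, and $Y+Z'=\Theta$ for each component $Z'$ of $Z_1$ of that dimension.}
Let $B$ be the largest abelian subvariety stabilizing $Y$, and let $\pi\colon A\to A/B$ be the quotient map. Then $Z_1$ is a $B$-torsor over $\pi(Z_1)$. As $L$ is ample on the fibres, the higher direct images of $(L\otimes P_y)|_{Z_1}$ vanish. So \eqref{eq:top} gives $\dim\pi(Z_1)\geq c-1$.

Let $Z'$ be any component of $Z_1$ with $\dim\pi(Z')\geq c-1$. It is a centre, so $Y$ is a component of $Z'^*$ by maximality. If an abelian subvariety $B'$ stabilizes $Y+Z'$, then $Y+B'\subseteq Z'^*$, and hence $B'\subseteq B$. Lemma \ref{lem:sum} therefore applies in $A/B$ and gives
\[
\dim(Y+Z')=\dim Y+\dim\pi(Z')\geq g-1 .
\]
Hence $Y+Z'=\Theta$. It follows that $B=0$ and $\dim Z'=c-1$.

\step{2}{The contradiction.}
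Let $\omega_{Z_1}$ be the dualizing sheaf and put $\sG=\omega_{Z_1}\otimes L^{-1}$. By \eqref{eq:top}, $H^0(\sG\otimes P_{-y})\neq0$ for $y\in Y$. So there is a component $Z'$ of dimension $c-1$ such that, for a dense set of $y\in Y$, some such section is non-zero at the generic point of $Z'$. Choose a birational morphism $\nu\colon\tilde Z\to Z'$, with $\tilde Z$ normal and projective, such that $N=\nu^*\sG/\text{torsion}$ is invertible.

The dual of the surjection $C|_{Z_1}$ induces a non-zero map $N^q\to N$. Thus $N$ has degree $\leq0$ with respect to an ample class. For $y$ in our dense set, $N\otimes\nu^*P_{-y}$ has a non-zero section, so it is trivial. Consequently $\nu^*P_y$ is independent of $y\in Y$.

Let $B_Y$ and $B_Z$ be the abelian subvarieties generated by $Y-Y$ and $Z'-Z'$. The homomorphism $a\mapsto\nu^*P_a$ kills $B_Y$ and has finite kernel on $B_Z$. Therefore
\[
\dim B_Y+\dim B_Z\leq g=\dim Y+\dim Z'+1 .
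\]
So $Y$ or $Z'$ is a translate of a non-zero abelian subvariety. That subvariety stabilizes $Y+Z'=\Theta$, which is impossible.
\end{proof}

\section{Zero-dimensional centres and examples}\label{sec:points}

\begin{lemma}\label{lem:point}
A closed point $x$ is compatible if and only if
\[
V_q^*(\Theta-x)=(\Theta-x)+\dv(s).
\]
In particular, the origin is compatible for some $t\neq0$ if and only if $[q]\Theta=\Theta$, and then $t$ is unique up to a scalar.
\end{lemma}

\begin{proof}
Compatibility means that the surjection $F_{q*}L\to L\to k(x)$ factors through an isomorphism $F_{q*}k(x)\to k(x)$. The functor $\Phi$ takes $L\to k(x)$ to $\theta_x\colon L^{-1}\to P_x$. As $\Phi$ is fully faithful, the condition says that $s\theta_x$ and $V_q^*\theta_x$ differ by an isomorphism $V_q^*P_x\cong P_x$. The last assertion follows because $t\mapsto s$ is bijective.
\end{proof}

\begin{lemma}\label{lem:stable}
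Suppose that $[q]\Theta=\Theta$. Then $V_q^*\Theta=q\Theta$, and $(A,\Theta)$ has a model over $\bF_{q^2}$ with Frobenius endomorphism $[q]$. In particular $A$ is supersingular. If $q=p$, it is superspecial.
\end{lemma}

\begin{proof}
Let $f$ be the $p$-rank and let $G=\ker V_q$. The divisor $V_q^*\Theta\equiv q\Theta$ consists of the $q^f$ distinct translates of $\Theta$ by $G(k)$, all with the same multiplicity. So $f\leq1$. If $f=1$, this divisor is reduced, and the identity component of $G$ stabilizes each of its components. Then $G$ is \'etale and $f=g\geq2$, which is absurd. So $f=0$ and $V_q^*\Theta=q\Theta$.

The divisor $q\Theta$ is a Frobenius pullback, so it is stable under $\ker F_q$. By faithful flatness, $V_q(\ker F_q)$ stabilizes $\Theta$, and is therefore trivial. Comparing orders gives $\ker F_q=\ker V_q$. For $q=p$ this kernel is $\alpha_p^g$, and $A$ is superspecial by \cite{Oor75}.

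In general, $[q]$ is the relative $q^2$-Frobenius followed by an isomorphism $(A,\Theta)^{(q^2)}\to(A,\Theta)$. This defines a $q^2$-linear automorphism of the graded ring $\bigoplus_nH^0(A,\sO_A(n\Theta))$. By Lang's theorem, its fixed ring gives the required model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centres}]
If a point $x$ is compatible, the two lemmas give $\dv(s)=(q-1)(\Theta-x)$, and this determines $x$. With Proposition \ref{prop:positive} we obtain (1).

The two lemmas also give the necessity in (2). Conversely, let $A$ be supersingular and defined over $\overline\bF_p$, and take $\Theta$ symmetric. For suitable $q$, the pair is defined over $\bF_{q^2}$ with Frobenius $[q]$. Then $[q]\Theta=\Theta$, and Lemma \ref{lem:point} applies.

For (3), suppose that the origin is a centre for both $\Delta_1$ and $\Delta_2$. Choose a common, sufficiently divisible $e$ and translates $\Theta_i$ with $(q-1)\Delta_i\sim(q-1)\Theta_i$. Then $[q]\Theta_i=\Theta_i$. Writing $\Theta_2=\Theta_1+a$, we get $(q-1)a=0$, so $(q-1)\Theta_1\sim(q-1)\Theta_2$. The uniqueness in Lemma \ref{lem:point} gives $\Delta_1=\Delta_2$.
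\end{proof}

\begin{example}\label{ex:two}
Let $p=2$ and let $A$ be superspecial. Then $[2]$ is the relative $4$-Frobenius followed by an isomorphism of PPAVs. So $[2]\Theta=\Theta+a$ for some $a$. Replacing $\Theta$ by $\Theta-a$, we have $[2]\Theta=\Theta$. Lemma \ref{lem:point} with $q=2$ gives $\Delta_A\in|\Theta|$. Hence $\Delta_A=\Theta$.
\end{example}

\begin{example}\label{ex:three}
Let $p=3$ and let $\omega$ be as in Theorem \ref{thm:theta}(3). Put $\pi=1+2\omega=\omega-\bar\omega$. As $1+\omega$ is invertible, exactly one translate of the theta divisor is invariant under $-\omega$; take it as $\Theta$. We may identify $(A,\Theta)^{(3)}$ with $(A,\Theta)$ so that Frobenius is $-\pi$ and Verschiebung is $\pi$. In particular $V_3^*\Theta=3\Theta$.

Define $\sigma$ by $\Tr(\theta\,\theta_a\,\theta_{\pi b-a})=\sigma(a,b)\,\theta_b$. It is a section of the line bundle on $A\times A$ with fibres $L|_a\otimes L|_{\pi b-a}\otimes L|_b^{-1}$. The identity of Hermitian forms
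\[
|a|^2+|\pi b-a|^2-|b|^2=|a-\omega b|^2+|a+\bar\omega b|^2
\]
shows that this bundle is numerically equivalent to the pullback of $L\boxtimes L$ by the automorphism $(a,b)\mapsto(a-\omega b,a+\bar\omega b)$. Both bundles are invariant under $-\omega$, so they are isomorphic. Thus $\sigma$ is a scalar multiple of $\theta(a-\omega b)\theta(a+\bar\omega b)$.

For $t=\theta^2$ we have $s(b)=\sigma(0,b)$, so $\dv(s)=2\Theta$. Lemma \ref{lem:point} gives $\Delta_A=\Theta$.
\end{example}

\begin{example}\label{ex:E8}
Let $p\in\{2,3\}$ and let $E$ be the supersingular elliptic curve. The $E_8$ lattice gives a principal polarization on $A=E\otimes_\bZ E_8$. The rotation subgroup $2.\Omega_8^+(2)$ of the Weyl group permutes the indecomposable factors. It is absolutely irreducible and has no proper subgroup of index at most $8$. So there is only one factor, and $\Theta$ is irreducible. For $p=2$, Example \ref{ex:two} applies. For $p=3$, Example \ref{ex:three} applies with $\omega\in\operatorname{Aut}(E)$ of order $3$.
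\end{example}

\section{Proof of Theorem \ref{thm:theta}}\label{sec:theta}

Take $q=p$ and $t=\theta^{p-1}$. By adjunction, $C$ induces the trace of Frobenius on $\omega_\Theta=L|_\Theta$. So $\Theta$ is $F$-pure, and it is strongly $F$-regular unless it properly contains a centre. By Theorem \ref{thm:centres}, its test ideal is trivial or is the ideal of one point. For $g\geq3$ this gives normality by Serre's criterion. For $g=2$ the curve $\Theta$ is smooth.

\begin{proof}[Proof of points (1)--(4)]
The test ideal is compatible with $C$ itself, so (1) follows from Lemmas \ref{lem:point} and \ref{lem:stable}. Points (2) and (3) are Examples \ref{ex:two} and \ref{ex:three}.

For fixed $p$ and $g$ there are finitely many superspecial PPAVs, all defined over finite fields. So for (4) it is enough to bound $p$. Take a family of finite type over $\bZ[1/3]$ containing all pairs $(A,\Theta)$ of dimension $g$ in characteristic different from $3$. Stratify the locus where $\Theta$ is geometrically irreducible into integral schemes. On a stratum of generic characteristic zero, the generic theta divisor has rational singularities \cite{EL97}. By \cite{Har98,MS97}, the closed fibres over a dense open subset are $F$-rational. Being Gorenstein, they are strongly $F$-regular. Noetherian induction leaves only finitely many characteristics.
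\end{proof}

\begin{proof}[Proof that $\Theta$ is $2$-quasi-$F$-regular]
We may assume that the test ideal is the ideal of the origin. By Section \ref{sec:points}, $[p]$ is bijective on points, $[p]\Theta=\Theta$ and $\dv(s)=(p-1)\Theta$.

Put $R=\sO_{\Theta,0}$ and $d=g-1$, and let $\eta$ span the socle of $H^d_\fm(R)$. Fix $E$ as in Section \ref{ss:qFr}. Then $M_1(0)\subseteq k\eta$, so $M=M_2(0)$ has finite length. Frobenius is injective on $H^d_\fm(R)$, hence on $H^d_\fm(W_2R)$. So $F(M)=M$. Assume, for a contradiction, that some $\tilde\eta\in M$ lifts $\eta$. Then $F\eta$ is a non-zero multiple of $\eta$.

\step{1}{Global classes.}
Let $T$ be a $k$-algebra of finite type and let $b\in(A\setminus0)(T)$. Put $Q_b=P_b^{-1}|_{\Theta_T}$. As $P_b^{-1}$ has no cohomology, the only cohomology group of $Q_b$ is
\[
H^d(\Theta_T,Q_b)=H^g(A_T,L^{-1}\otimes P_b^{-1}).
\]
This is an invertible $T$-module, dual to $H^0(A_T,L\otimes P_b)$, and it commutes with base change. Let $[Q_b]$ be the invertible $W_2\sO_{\Theta_T}$-module obtained by taking Teichm\"uller lifts of transition functions. There is an exact sequence, functorial in $T$,
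\begin{equation}\label{eq:W2}
0\to H^d(\Theta_T,Q_{pb})\xrightarrow{\ V\ }H^d(\Theta_T,[Q_b])\to H^d(\Theta_T,Q_b)\to0 .
\end{equation}

A trivialization of $Q_b$ near $0\times\Spec T$ sends $\eta$ and $\tilde\eta$ to classes $\eta_b\in H^d(Q_b)$ and $\tilde\eta_b\in H^d([Q_b])$. The socle class is Serre dual to evaluation at the origin, and $\theta_b(0)=\theta(b)$. Hence, for any trivialization,
\begin{equation}\label{eq:eta}
\eta_b=0\quad\Longleftrightarrow\quad b\in\Theta(T).
\end{equation}

\step{2}{For a closed point $b\in\Theta\setminus0$, the map $M\to H^d([Q_b])$ is zero.}
The assertion does not depend on the trivialization, because $M$ is a $W_2R$-module. Write $b=pa$ with $a\in\Theta\setminus0$. By \eqref{eq:W2} and \eqref{eq:eta}, the image of $M$ in $H^d([Q_a])$ lies in $VH^d(Q_b)$.

The Frobenius map $H^d(Q_b)\to H^d(Q_{pb})$ is dual to \eqref{eq:s}. It is zero because $s(b)=0$. As $FV=VF$, the map $F\colon H^d([Q_a])\to H^d([Q_b])$ kills the image of $M$. We conclude by $F(M)=M$.

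\step{3}{For general $b\in\Theta$ and every $v\in T_b\Theta$, we have $\tilde\eta_{b+\epsilon v}=0$ over $k[\epsilon]/(\epsilon^2)$.}
Let $\Spec T$ be a small affine open subset of $\Theta\setminus0$, and let $b$ be the tautological point. By \eqref{eq:eta}, $\tilde\eta_b=V(u)$ for some $u$ in the invertible module $H^d(\Theta_T,Q_{pb})$. By Step 2 and \eqref{eq:W2}, $u$ vanishes at every closed point. As $T$ is reduced, $u=0$. Now specialize along $T\to k[\epsilon]$.

\step{4}{For general $b\in\Theta$ we have $T_b\Theta=T_{pb}\Theta$ inside $T_0A$.}
For a $k$-algebra $B$ define
\[
\delta\colon W_2(B[\epsilon])\to B[\epsilon],\qquad
(x_0+\epsilon y_0,\ x_1+\epsilon y_1)\mapsto x_0^p+\epsilon\,(x_0^{p-1}y_0+y_1).
\]
This is a ring homomorphism. Indeed, over a torsion-free ring $B$ the ghost component $w_1$ takes values in $B[p\epsilon]\cong B[\epsilon]$, and $\delta$ is its reduction modulo $p$.

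On $W_2(B)$ the map $\delta$ is restriction followed by Frobenius. On Teichm\"uller lifts it is given by
\[
\delta\big([f(1+\epsilon h)]\big)=f^p(1+\epsilon h).
\]
So extension of scalars along $\delta$ takes $[Q_{b+\epsilon v}]$ to $Q_{pb+\epsilon v}$. The induced map on cohomology takes $\tilde\eta_{b+\epsilon v}$ to $(F\eta)_{pb+\epsilon v}$. By Step 3, $\eta_{pb+\epsilon v}=0$ for $v\in T_b\Theta$. By \eqref{eq:eta}, this means $v\in T_{pb}\Theta$. Both tangent spaces are hyperplanes, so they are equal.

\step{5}{Conclusion.}
By Step 4, every affine coordinate $f\in k(\Theta)$ of the Gauss map satisfies $[p]^*f=f$. Since $[p^n]^*f$ is a $p^n$-th power for every $n$, the function $f$ is constant. So the Gauss map is constant. As $g\geq2$, some non-zero invariant vector field is then tangent to $\Theta$. This contradicts the triviality of the scheme-theoretic stabilizer of $\Theta$.
\end{proof}

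\section{Proof of Theorem \ref{thm:pairs}}\label{sec:pairs}

A divisorial centre has coefficient at least $1$ in $\Delta$. So the statement on strong $F$-regularity follows from Theorem \ref{thm:centres}. It remains to prove quasi-$F$-regularity at the origin for $\Delta=\Delta_A$, assuming $\lfloor\Delta\rfloor=0$.

We use the following case of the theorem of Emerton and Kisin \cite{EK01}. Let $\sG$ be a lisse rank one sheaf of finite order on a variety $X$ over a finite field of characteristic $p$, with coefficients in a finite unramified extension of $\bZ_p$. Then, on the closed $p$-adic unit disc, the rational function $L(X,\sG,T)$ has the same zeros and poles as
\[
\prod_i\det\big(1-T\operatorname{Fr}\mid H^i_c(X_k,\sG)[1/p]\big)^{(-1)^{i+1}}.
\]
We write $\bZ_q=W(\bF_q)$.

\begin{proof}[Proof of quasi-$F$-regularity]
Choose $q=p^e$, $\Theta$ and $t$ as in Section \ref{sec:points}, so that $\dv(s)=(q-1)\Theta$. Put $R=\sO_{A,0}$, $D=\Delta-\Theta$ and $u=t/\theta^{q-1}$. Then $(q-1)D=\dv(u)$, so $\varphi=[u]F^e$ is an endomorphism of $W_n\sO_A(D)$. Locally this sheaf is isomorphic to $W_n\sO_A(\Delta)$.

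For $n=1$ the sheaf is $L^{-1}$ and $\varphi$ is dual to $C$. So $\varphi$ is injective on $H_1(D)$, and it fixes a generator $\eta$ of the socle. As $\tau(R,\Delta)=\fm$, we have $M_1(D)\subseteq k\eta$.

Assume that the pair is not quasi-$F$-regular. Then for each $n$ there is an $E$ for which $M_n(D)$ maps onto $k\eta$.

\step{1}{The group $G_n=H_n(D)^{\varphi=1}$ is free of rank one over $\bZ_q/p^n$, generated by a lift of $\eta$.}
Given $i$, choose $0\leq j<e$ with $e\mid i+j$. Then $F^j$ maps $M_1(p^iD)$ into $M_1(p^{i+j}D)\cong M_1(D)$. Hence $\varphi$ has rank at most one on each graded piece of $M_n(D)$. It follows that $\varphi^nM_n(D)$ has finite length over $W(k)$. This module still maps onto $k\eta$. Since $\varphi-1$ is surjective on $\varphi$-stable modules of finite length, $\eta$ has a lift $\tilde\eta\in G_n$. Moreover $p^{n-1}\tilde\eta=V^{n-1}F^{n-1}\eta\neq0$.

If $\xi\in H_1(D)$ is fixed by $\varphi$ and $f\in\fm$, then $\varphi^a(f\xi)=f^{q^a}\xi=0$ for $a\gg0$. So $f\xi=0$, and $G_1=\bF_q\eta$. The fixed points in $H_1(p^iD)$ inject into $G_1$ by $F^j$. Thus $|G_n|\leq q^n$, which proves Step 1.

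\step{2}{Passing to \'etale sheaves.}
The map $\varphi-1$ is surjective on $W_n\sO_A(D)$ in the \'etale topology. Let $\sL$ be the rank one $\bZ_q$-sheaf on $A^\circ=A\setminus\Supp\Delta$ generated by $[v]$, where $v^{q-1}=u^{-1}$. Such a $v$ exists \'etale locally exactly where $D$ is integral. So the kernel of $\varphi-1$ is the extension by zero of $\sL/p^n$, which we denote by the same symbol. As $H^{g-1}_\fm(W_nR(D))=0$, we get $H^g_{\{0\}}(A,\sL/p^n)=G_n$.

Choose a power $r$ of $q$ such that $A$, $\Theta$ and $u$ are defined over $\bF_{r^2}$, with Frobenius endomorphism $[r]$. This Frobenius acts on $G=\varprojlim G_n\cong\bZ_q$ by a unit $\alpha$.

Let $\nu\geq1$ and $Q=r^\nu$, and take $b\in A(\bF_{Q^2})=A[Q-1]$. The line bundle $P_{-b}$ defines a rank one $\bZ_Q$-sheaf $\chi_b$ on $A_{\bF_{Q^2}}$, with monodromy in $\mu_{Q-1}$ and trivialized at the origin. We have $\chi_{\ell b}=\chi_b^{\otimes\ell}$. Let $L_b(T)\in\bQ(\mu_{Q-1})(T)$ be the $L$-function of $\sL\otimes\chi_b$ on $A^\circ_{\bF_{Q^2}}$.

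\step{3}{The number $\alpha^{-\nu}$ is a zero or pole of $L_b$ if and only if $b\notin\Theta$.}
Modulo $p$, the cohomology of $\sL\otimes\chi_b$ consists of the fixed points of the $Q$-linear iterate of $\varphi$ on $H^*(A,L^{-1}\otimes P_{-b})$. This space is a line in degree $g$. By \eqref{eq:s} and Section \ref{sec:points}, applied with $Q$ in place of $q$, the iterate is zero exactly when $\theta(b)^{Q-1}=0$.

So for $b\in\Theta$ the cohomology of $\sL\otimes\chi_b$ vanishes. For $b\notin\Theta$ it is free of rank one and lies in degree $g$. In that case the image of $\eta$ is non-zero, since it pairs with $\theta_b$ to give $\theta(b)$. Hence $G\otimes\bZ_Q\to H^g_c(A^\circ,\sL\otimes\chi_b)$ is an isomorphism, and Frobenius acts by $\alpha^\nu$. Now apply \cite{EK01}.

\step{4}{Galois conjugation.}
By Step 3, $\alpha$ is algebraic over $\bQ$. Choose a multiple $N$ of $q-1$ with $\bQ(\alpha)\cap\bQ^{\rm ab}\subseteq\bQ(\mu_N)$, and a prime $\ell>r$ with $\ell\equiv1\pmod N$.

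Let $\nu\equiv1\pmod{\ell-1}$, so that $\ell\nmid Q-1$. There is an automorphism of $\overline\bQ$ that fixes $\alpha$ and raises the elements of $\mu_{Q-1}$ to the $\ell$-th power. It fixes $\mu_{q-1}$, so it carries $L_b$ to $L_{\ell b}$. By Step 3, $[\ell]$ preserves $\Theta(\bF_{Q^2})$.

As $\nu$ varies, these points are dense in $\Theta$ by the Lang--Weil estimate. Hence $[\ell]\Theta=\Theta$. But then $[\ell]^*\Theta\equiv\ell^2\Theta$ contains $\ell^{2g}$ distinct translates of $\Theta$. This is impossible for $g\geq2$.
\end{proof}

\end{document}
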